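\documentclass[a4paper]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{st}{Theorem}[section]
\newtheorem{prop}[st]{Proposition}
\theoremstyle{definition}
\newtheorem{num}[st]{}

\newcommand{\Ga}{\Gamma}
\newcommand{\Th}{\Theta}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rmap}{\longrightarrow}
\DeclareMathOperator{\asdim}{asdim}
\newcommand{\pf}{\par\noindent\emph{proof}: }

\begin{document}

\title{Exactness and Asymptotic Dimension of Small Cancellation Groups; The Graphical Case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which finitely generated graphical $C'(1/6)$ groups are exact. Such a group is exact if and only if its defining graphs have property A, and this is decided by counting edges and vertices of subgraphs. In that case its asymptotic dimension is \emph{at most two}; otherwise it is \emph{infinite}. The same method shows that the group embeds coarsely in Hilbert space if and only if its defining graphs do. No lacunarity and no wall structure are assumed.
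\par {\bf Keywords}: graphical small cancellation, exact groups, asymptotic dimension, coarse embeddings, large girth.
\end{abstract}

\tableofcontents

\section{Introduction}

In the large scale geometry of groups, three regularity properties have a central role: finite asymptotic dimension, exactness (that is, Yu's property A), and coarse embeddability in Hilbert space. Each one implies the next, and the last one implies the coarse Baum-Connes conjecture (\cite{HR,Oz,Yu}).

The main source of groups without these properties is graphical small cancellation. One starts with a sequence $\Ga=(\Ga_i)$ of finite labelled graphs and imposes as relations the words read along their cycles. The graphs then embed in the Cayley graph of the resulting group $G(\Ga)$, so their bad behaviour is inherited by the group. It is much less clear whether \emph{good} behaviour is inherited. Infinitely many copies of the graphs pass through each point, and they overlap along trees of unbounded size. Hence the permanence theorems for relatively hyperbolic groups (\cite{DG,Osin}) do not apply.

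The method goes back to Gromov, who applied it to expanders (\cite{Gro}; see also \cite{Ol,Gru}). Willett proved that graphs of large girth and minimal degree at least three fail property A (\cite{Wi}). Arzhantseva and Osajda obtained the Haagerup property for $G(\Ga)$ when the graphs carry suitable walls (\cite{AO}), and Osajda constructed coarsely embeddable groups which are not exact (\cite{Os}). In the \emph{classical} $C'(1/6)$ case, where every $\Ga_i$ is a cycle, Sledd proved that the asymptotic dimension (even the Assouad-Nagata dimension) is at most two (\cite{Sl}). For general graphs the following questions have, to our knowledge, remained open:

\par 1) For which $\Ga$ is $G(\Ga)$ exact? Is it enough that $\Ga$ has property A?
\par 2) What is the asymptotic dimension of $G(\Ga)$? Can it be infinite while $G(\Ga)$ is exact?
\par 3) Does $G(\Ga)$ embed coarsely in Hilbert space as soon as $\Ga$ does?

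We answer all three by one construction. We cut the Cayley graph into layers of relators and build, one layer after another, circle valued functions which wind around the circle on every large connected set. Short relators make such a function vary more slowly in the next layer. Long relators leave enough room to choose it almost freely.

Several ideas of other authors enter the proof. The description of the layers rests on the systolic nerve of Osajda and Prytu\l{}a (\cite{OP}), which goes back to Wise in the classical case. Contracting projections between spheres appear in \cite{Os2}, and the use of expansion to improve a cover is in the spirit of \cite{BL}. Removing leaves and long threads is a known device in graph colouring (see e.g.\ \cite{GGH}). The relation between amenability and edge density for graphs of large girth appears in \cite{El,Wi}. What has to be added is a way of extending the functions over long relators \emph{without loss} in the Lipschitz constant, whatever the number of relators or of threads involved (\ref{ears}, \ref{upper}).

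Section 2 deals with graphs alone: we prove that, for large girth, property A implies asymptotic dimension at most one (theorem \ref{graphs}). In section 3 we describe the layers and prove the main technical result (proposition \ref{slab}). Section 4 contains the answers, for any $C'(1/6)$ family $\Ga$ over a finite alphabet:

\par 4) $G(\Ga)$ is exact if and only if $\Ga$ has property A, if and only if the maximal edge-to-vertex ratio of subgraphs of $\Ga_i$ tends to $1$. See theorem \ref{main};
\par 5) If $G(\Ga)$ is exact then $\asdim G(\Ga)\leq 2$, and this bound is sharp. See theorem \ref{main} and \ref{examples};
\par 6) $G(\Ga)$ embeds coarsely in Hilbert space if and only if $\Ga$ does. See theorem \ref{hilbert}.


\section{Graphs of Large Girth}

\subsection{Coarse Properties of Families}

\begin{num}
{\bf Graphs}: All graphs are countable and locally finite, and their edges are intervals of length $1$. An \emph{arc} is an embedded compact interval; its ends need not be vertices. The \emph{girth} is the length of a shortest cycle. The \emph{density} of a finite graph is the maximum of $|E(H)|/|V(H)|$ over its non-empty subgraphs $H$.
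\end{num}

\begin{num}\label{coarse}
{\bf Coarse properties}: The \emph{$r$-components} of a subset of a metric space are the classes of the equivalence relation on it generated by $d(x,y)\leq r$. Consider a family of connected graphs, viewed as metric spaces on their vertex sets. All constants below are required to be the same for all members of the family.
\begin{enumerate}
\item The family has \emph{asymptotic dimension} $\leq n$ if for every $r$ there is $D$ such that each member has a colouring by $n+1$ colours in which the $r$-components of each colour have diameter $\leq D$. (This makes sense for any family of metric spaces.)
\item It has \emph{property A} if for every $\theta>0$ there is an integer $\rho$ such that, in each member, one can assign to each vertex $x$ a probability measure $\xi_x$ on the vertices of the ball $B(x,\rho)$, with $\|\xi_x-\xi_y\|_1\leq\theta$ for adjacent $x,y$.
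\item It \emph{embeds coarsely in Hilbert space} if its members admit $1$-Lipschitz maps $f$ to Hilbert space with $\|f(x)-f(y)\|\geq \omega(d(x,y))$, for one function $\omega$ tending to infinity.
\end{enumerate}
Finite asymptotic dimension implies property A (\cite{HR}). Property A passes to families of isometrically embedded subgraphs: push the measures forward by a nearest point map. A finitely generated group is exact if and only if its Cayley graph has property A (\cite{HR,Oz}).
\end{num}

\begin{num}\label{weights}
{\bf Lemma and definition}: \emph{A $\theta$-weighting of a graph assigns numbers $w(x,y)\geq 0$ to the ordered pairs of adjacent vertices, such that}
\[ \sum_y w(x,y)\leq 1\ \ \mbox{for every vertex } x,\qquad w(x,y)+w(y,x)\geq 1-\theta\ \ \mbox{for every edge } xy .\]
\emph{If a family has property A and $\theta>0$, then all its members of sufficiently large girth have a $\theta$-weighting.}
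\end{num}

\pf Take $\rho$ and $\xi$ as in \ref{coarse}.2, and a member of girth $>2\rho+2$. For adjacent $x,y$ put
\[ A_{xy}=\{z: d(y,z)<d(x,z)\},\qquad w(x,y)=\xi_x(A_{xy}).\]
Geodesics of length $\leq\rho$ are unique. So, for fixed $x$, the sets $A_{xy}\cap B(x,\rho)$ are disjoint, which gives the first inequality. No vertex of $B(y,\rho)$ is equidistant from $x$ and $y$, since there is no cycle of length $\leq 2\rho+1$. Hence $w(y,x)=1-\xi_y(A_{xy})\geq 1-w(x,y)-\theta$. \qed

\subsection{Phases on Sparse Graphs}

\begin{num}
{\bf Phases}: Put $\T=\mathbb{R}/\mathbb{Z}$. A \emph{phase} on a subset $Z$ of a graph is a continuous map $h:Z\rmap\T$. It has \emph{slope} $\leq\sigma$ on a subset if it is $\sigma$-Lipschitz along each arc in that subset. A subset $E\subset Z$ is called \emph{flat} if it is path connected and $h(E)\neq\T$. Note that any two points of a flat set are joined by an arc inside it.
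\end{num}

\begin{num}\label{colour}
{\bf Lemma}: \emph{Let $h$ be a phase on $Z$ of slope $\leq 1/(4r)$. Let $V\subset Z$ be a set of vertices such that any two of them at distance $\leq r$ are joined in $Z$ by a path of length $\leq r$. Then $V$ has a colouring by two colours in which every $r$-component of either colour is contained in a flat set.}
\end{num}

\pf Colour $x$ according to the half circle, $[0,1/2)$ or $[1/2,1)$, which contains $h(x)$. To an $r$-component add the paths joining its points at distance $\leq r$. The result is path connected, and on it $h$ stays within $1/8$ of a half circle. \qed

\begin{prop}\label{ears}
Let $L\geq 1$ be an integer and $\eta=1/(9L)$. Let $\La$ be a graph of girth $>3L$ and $R$ a set of vertices, called roots, such that
\[ |E(H)|\leq (1+\eta)\,|V(H)\setminus R|\qquad\mbox{for every finite subgraph } H\subset\La .\]
Then any map $R\rmap\T$ extends to a phase on $\La$ of slope $\leq 1/L$ whose flat sets have diameter $\leq 4L$ and contain at most one root.
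\end{prop}

\pf An arc with $k$ edges joining two roots satisfies $k\leq(1+\eta)(k-1)$, so $k>9L$. It is therefore enough to find an extension of slope $\leq 1/L$ which maps every arc of length $4L$ onto $\T$. These conditions are preserved by locally uniform limits. By the Arzel\`a-Ascoli theorem we may assume that $\La$ is finite.

Call \emph{thread} an edge path which is an arc of length $3L$ and whose interior vertices have degree two and are not roots. We claim that, if $\La$ has an edge, then it has either a thread or a vertex of degree one which is not a root. Discard the isolated vertices, and assume that all non-roots have degree $\geq2$. Let $e$ be the number of edges and $v$ the number of non-roots. Then
\[ 0\leq \sum_{x\notin R}(\deg x-2)+\sum_{x\in R}\deg x=2e-2v\leq 2\eta v\leq 2\eta e .\]
Call \emph{nodes} the roots and the vertices of degree $\geq 3$. Their degrees add up to at most $6\eta e$. A component without nodes is a cycle of length $>3L$, and it contains a thread. If there is no such component, the nodes cut $\La$ into at most $3\eta e=e/(3L)$ chains, and one of them contains a thread. This proves the claim.

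The hypotheses pass to subgraphs. So $\La$ is obtained from a set of vertices containing $R$ by attaching, one at a time, edges (along one end) and threads (along both ends). We define $h$ in this order, starting with the given values on $R$ and arbitrary values on the other initial vertices. On a new edge, let $h$ increase with slope exactly $1/L$ away from the old end. On a new thread $[0,3L]$, let it increase with slope exactly $1/L$ from both ends up to a point $u$, the \emph{peak}. Continuity means that
\[ h(0)+u/L=h(3L)+(3L-u)/L \quad\mbox{in }\T .\]
The solutions are spaced $L/2$ apart, so we can choose $L<u<2L$.

Whatever is attached later to a point leaves it in an ascending direction. So a peak has exactly two descending directions, and any other point has at most one. Let $\alpha$ be a flat arc. Each monotone part of $\alpha$ has length $<L$, and each interior local maximum is a peak. Suppose there are two consecutive interior local maxima. Descending from a peak for a time $<L$, one stays in the interior of its thread. So the local minimum between them is interior to both threads. Distinct threads have disjoint interiors, hence the two peaks coincide, which is impossible on an arc. Thus $\alpha$ has at most one interior local maximum, so at most four monotone parts, and its length is $<4L$. \qed

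\begin{st}\label{graphs}
(the case of graphs): Let $\Ga$ be a family of finite connected graphs in which only finitely many members have girth below any given bound. The following are equivalent:
\begin{enumerate}
\item $\Ga$ has property A;
\item for every $\eta>0$, all but finitely many members have density $\leq 1+\eta$;
\item $\asdim\Ga\leq 1$.
\end{enumerate}
\end{st}

\pf Summing a $\theta$-weighting over a subgraph $H$ gives $(1-\theta)|E(H)|\leq|V(H)|$. So 1 implies 2, by \ref{weights}. Assume 2 and let $r\geq1$ be an integer. Then \ref{ears}, with $L=4r$ and no roots, applies to all but finitely many members, and \ref{colour} gives their colourings. The remaining members have bounded diameter. So 3 holds. Finally 3 implies 1 (see \ref{coarse}). \qed


\section{Layers in the Cayley Graph}

\subsection{Graphical Presentations}

\begin{num}\label{pres}
{\bf The condition $C'(1/6)$} (\cite{Ol,Gru,Os}): Let $S$ be a finite set. Let $\Ga=(\Ga_i)$ be a family of finite connected graphs, each containing a cycle, whose edges are oriented and labelled by $S$. We assume that no two members are isomorphic as labelled graphs, and that paths without backtracking read reduced words. Put
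\[ G=G(\Ga)=\langle\, S \mid \mbox{the words read along closed paths in the } \Ga_i \,\rangle .\]
An edge path without backtracking in $\Ga_i$ is a \emph{piece} if the same word is read along a path in some $\Ga_j$ (possibly $j=i$), and no label preserving isomorphism $\Ga_i\rmap\Ga_j$ takes the first path to the second. The family satisfies $C'(1/6)$ if every piece in $\Ga_i$ has length less than $1/6$ of the girth of $\Ga_i$.

Two distinct members cannot have shortest cycles reading the same word. Hence only finitely many members have girth below any given bound, and \ref{graphs} applies to $\Ga$.
\end{num}

\begin{num}\label{ass}
{\bf Assumption}: From now on $\Ga$ satisfies $C'(1/6)$, its members are simplicial, and every letter of $S$ occurs in $\Ga$.

The last two conditions are no restriction in \ref{main} and \ref{hilbert}. Indeed, we can delete the unused letters and then replace each letter by a product of three new ones, subdividing the edges. This changes $G$ only by free factors which are finitely generated free groups, and $\Ga$ only by uniform quasi-isometries.
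\end{num}

\begin{num}\label{facts}
{\bf Relators and their levels}: Let $\Om$ be the Cayley graph of $(G,S)$. A \emph{relator} is a subgraph $\Th\subset\Om$ which is the image of a label preserving map $\Ga_i\rmap\Om$. The relators cover $\Om$. Fix a relator $\Th_0$. The \emph{level} of a relator is its distance from $\Th_0$ in the graph whose vertices are the relators, two being adjacent if they meet. We use the following known facts.
\begin{enumerate}
\item Every label preserving map $\Ga_i\rmap\Om$ is an isometric embedding (\cite{Ol}; Lemma 2.15 in \cite{GS}).
\item The intersection of two distinct relators is empty or a tree. Three relators which meet pairwise have a common point (section 6 in \cite{OP}).
\item If two relators of level $n-1$ meet the same relator of level $n$, then they meet each other.
\item If two relators of level $n\geq1$ meet, then some relator of level $n-1$ meets both.
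\end{enumerate}
For the last two: the nerve of the cover of $\Om$ by relators is systolic (section 7 in \cite{OP}), and 3, 4 are the convexity of balls and the triangle condition in the $1$-skeleton of a systolic complex (\cite{Ch}; section 7 in \cite{JS}).
\end{num}

\begin{num}\label{nott}
{\bf Notation}: For a relator $\Th$, let $g=g(\Th)$ be its girth and $a=a(\Th)$ the largest integer $<g/6$. An edge path without backtracking in two distinct relators is a piece, so the tree $\Th\cap\Th'$ has diameter $\leq a(\Th)$.

Let $B_n$ be the union of the relators of level $\leq n$ (empty for $n<0$). The $n$-th \emph{layer} is $U_n=B_n\setminus B_{n-1}$, and we write $\ell(x)=n$ for $x\in U_n$. A relator of level $n$ is contained in $U_{n-1}\cup U_n$. In particular $\ell$ varies by at most $1$ on each closed edge.
\end{num}

\subsection{The Retraction on the Previous Layer}

\begin{num}\label{foot}
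{\bf Lemma and definition}: \emph{Let $\Th$ be a relator of level $n\geq1$. Its foot is $F=\Th\cap B_{n-1}$. The height $t(x)$ of a point $x\in\Th$ is its distance to $F$ in $\Th$. The collar of $\Th$ is the set where $t<g/2-a$; it contains the set where $t\leq g/3$.}
\begin{enumerate}
\item \emph{$F$ is a tree of diameter $\leq 2a$.}
\item \emph{For $x$ in the collar, there is exactly one arc in $\Th$ of length $<g/2-a$ which joins $x$ to $F$ and meets $F$ only at its end. We call it the stem of $x$, and denote its end by $b(x)$.}
\item \emph{If $x\in\Th$ lies in another relator $\Th'$ of level $n$ (we say that $x$ is shared), then $t(x)\leq a$, and $x$ has the same stem and the same height in $\Th$ and in $\Th'$.}
\end{enumerate}
\end{num}

\pf The foot is the union of the trees $\Th\cap\Th'$, for $\Th'$ of level $n-1$ meeting $\Th$. These trees have diameter $\leq a$, and they meet pairwise by \ref{facts}.3 and \ref{facts}.2. So $F$ is connected, of intrinsic diameter $\leq 2a<g/2$, and it cannot contain a cycle.

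A shortest path from $x$ to $F$ is an arc as in 2. Two distinct such arcs, together with the arc in $F$ joining their ends, would contain a cycle of length $<2(g/2-a)+2a=g$.

In 3, the tree $\Th\cap\Th'$ meets $B_{n-1}$, by \ref{facts}.4 and \ref{facts}.2. Take an arc in this tree from $x$ to $B_{n-1}$, stopped when it first reaches $B_{n-1}$. Its length is at most $\min(a(\Th),a(\Th'))$. Since $a<g/2-a$, it is the stem of $x$ in both relators. \qed

\begin{num}\label{desc}
{\bf Remark}: By uniqueness, the stem of a point close to $x$ is obtained from the stem of $x$ by adding or deleting a short arc. So, on the collar minus the foot, $b$ is locally constant and $t$ has exactly one descending direction at each point. Each edge of the collar which is not in the foot is the first edge of the stem of one of its ends, the higher one.
\end{num}

\begin{num}\label{retr}
{\bf Lemma}: \emph{For $n\geq1$ there is a continuous retraction $q:B_n\rmap B_{n-1}$ with the following properties, for every relator $\Th$ of level $n$. It maps $\Th$ into its foot $F$; it satisfies $q(x)=b(x)$ if $t(x)\leq a$; and on the edges of $\Th$ which are not in $F$ it has Lipschitz constant at most}
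\[ \kappa(g)=\frac{2a}{g-4a}<1 .\]
\end{num}

\pf By \ref{foot}.1 there is a point $c\in F$ within distance $a$ of all points of $F$. For $x\in\Th$ put $q(x)=b(x)$ if $t(x)\leq a$, and $q(x)=c$ outside the collar. In between, let $q(x)$ be the point reached after the fraction $(t(x)-a)/(g/2-2a)$ of the arc from $b(x)$ to $c$ in $F$. By \ref{desc} this is continuous, with speed at most $a/(g/2-2a)=\kappa(g)$ off the foot. By \ref{foot}.3, the definitions on different relators agree at shared points. Finally, $\kappa(g)<1$ because $6a<g$. \qed

\subsection{Extension of Phases}

\begin{num}\label{setup}
{\bf Short and long relators}: Fix an integer $L\geq 1$. Choose an integer $s\geq 40L$, and call a relator \emph{long} if $g>6s$ and \emph{short} otherwise. If $\Ga$ has property A, take $s$ so large that every long relator has a $1/(20L)$-weighting (see \ref{weights}). The short relators have finitely many isomorphism types. So there are constants $0<\kappa<1$ and $d_0\geq s$ such that each of them has $\kappa(g)\leq\kappa$ and diameter $\leq d_0$. These choices depend only on $\Ga$ and $L$.

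Given $n\geq 0$, let $\La\subset U_{n+1}$ be the set of points of height $\geq s$ in the long relators of level $n+1$. It is a subgraph, since $s$ is an integer. Its points of height exactly $s$ are vertices; we call them roots, and denote their set by $R$. Note that a long relator has $s\leq a$ and $g>240L$.
\end{num}

\begin{num}\label{upper}
{\bf Lemma}: \emph{Any map $R\rmap\T$ extends to a phase on $\La$ of slope $\leq1/L$ such that each flat set is of one of the following two types:}
\begin{enumerate}
\item[(i)] \emph{it has diameter $\leq 4L$ and contains at most one root;}
\item[(ii)] \emph{it lies in one relator and contains no root.}
\end{enumerate}
\emph{If $\Ga$ has property A, the phase can be chosen so that all flat sets are of type (i).}
\end{num}

\pf \emph{The general case}. Let $\Th$ be long, of level $n+1$. For $x\in\La$ in the collar of $\Th$, let $x_0$ be the root on the stem of $x$; it is a locally constant function of $x$. Let $u(x)$ be the least real number $u\geq g/4$ with $h(x_0)+(u-s)/L=0$ in $\T$. Then $u(x)<g/4+L<g/3$. Put
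\[ h(x)=h(x_0)+\frac{\min(t(x),u(x))-s}{L} \]
on this part of the collar, and $h=0$ outside the collar. This is continuous and has slope $\leq 1/L$. At shared points it does not depend on $\Th$, by \ref{foot}.3.

Let $E\subset\La$ be flat. Suppose that it contains a point of height $\geq g/4$ in some long $\Th$. Any path in $\Th$ which descends from height $g/4$ to height $g/4-L$ is mapped onto $\T$. Points of height $\geq g/4-L>a$ are not shared and are not roots. So a path in $E$ starting at our point neither leaves $\Th$ nor reaches a root, and $E$ is of type (ii).

Otherwise $x_0$ is defined and constant on $E$, so $E$ contains at most one root, and $h=h(x_0)+(t-s)/L$ on $E$. By \ref{desc} and \ref{foot}.3, $t$ has no interior local maximum on an arc in $E$. Such an arc has at most two monotone parts, each of length $<L$. So $E$ is of type (i).

\emph{The case of property A}. We check the hypotheses of \ref{ears}. Call an edge of $\La$ \emph{low} if, in some long relator of level $n+1$ containing it, one of its ends has height $<g/4$. A low edge lies in the collar. So it is the first edge of the stem of its higher end, and this end is not a root.

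At a highest vertex of a cycle in $\La$, the two edges of the cycle cannot both be low, since the stem is unique. So the cycle contains a point of height $\geq g/4$ in some long $\Th$. If its length were $\leq 3L$, then, starting from this point, it would never reach a shared point of $\Th$, because $g/4-3L>a$. It would thus lie in $\Th$, whose girth is $>3L$. Hence $\La$ has girth $>3L$.

For each long $\Th$ of level $n+1$, choose a $1/(20L)$-weighting $w_\Th$. Let $\tau:\Th\rmap[0,1]$ be $0$ for $t\leq g/6$, $1$ for $t\geq g/4$, and linear in $t$ in between. For an edge $xy$ of $\La\cap\Th$, let $\delta(x,y)=1$ if $x$ is in the collar and its stem begins with this edge, and $\delta(x,y)=0$ otherwise. Put
\[ w(x,y)=(1-\tau(x))\,\delta(x,y)+\tau(x)\,w_\Th(x,y) .\]
At a shared vertex $\tau=0$ and the stem does not depend on $\Th$. Therefore $w$ is well defined on $\La$, and $\sum_y w(x,y)\leq 1$ for every vertex $x$. This sum is $0$ at a root, where $\tau=0$ and the stem leaves $\La$. For an edge $xy$, either $\tau(x)=\tau(y)=1$, or the edge is low and $\delta(x,y)+\delta(y,x)=1$. In both cases
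\[ w(x,y)+w(y,x)\ \geq\ 1-\frac{1}{20L}-|\tau(x)-\tau(y)|\ \geq\ 1-\frac{1}{20L}-\frac{12}{g}\ \geq\ 1-\frac{1}{10L}. \]
Summing over a finite subgraph $H$, we get $(1-\frac1{10L})|E(H)|\leq|V(H)\setminus R|$. Since $(1-\frac1{10L})^{-1}\leq 1+\frac1{9L}$, proposition \ref{ears} applies. \qed

\begin{num}\label{step}
{\bf Lemma}: \emph{Let $n\geq0$ and $m<n$. Let $h$ be a phase on $B_n\setminus B_m$, of slope $\leq\sigma$ on $U_n$. Then $h$ extends to a phase on $B_{n+1}\setminus B_m$, of slope $\leq\max(\kappa\sigma,1/L)$ on $U_{n+1}$, such that each flat set of the extension satisfies one of the following:}
\begin{enumerate}
\item[(a)] \emph{it lies within distance $d_0+4L$ of a flat set of $h$;}
\item[(b)] \emph{it has diameter $\leq 4L$;}
\item[(c)] \emph{it lies in a relator.}
\end{enumerate}
\emph{If $\Ga$ has property A, then (c) can be omitted.}
\end{num}

\pf The relators of level $n+1$ miss $B_m$, and their feet lie in $U_n$. Let $Z$ be the union of $B_n\setminus B_m$, the short relators of level $n+1$, and the points of height $\leq s$ in the long ones. Shared points of a short relator have height $<s$. Hence $Z$ and $\La$ are closed subsets of $B_{n+1}\setminus B_m$ with
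\[ Z\cup\La=B_{n+1}\setminus B_m,\qquad Z\cap\La=R .\]
The retraction $q:B_{n+1}\rmap B_n$ maps $Z$ to $B_n\setminus B_m$ and moves its points by at most $d_0$. Extend $h$ to $Z$ as $h\circ q$, and then from $R$ to $\La$ by \ref{upper}. By \ref{retr}, the slope on $Z\cap U_{n+1}$ is at most $\kappa\sigma$ in the short relators and $0$ in the long ones. This gives the bound on the slope.

Let $E$ be flat. If $E\subset\La$, then (b) or (c) holds by \ref{upper}, and (b) holds in the case of property A. Otherwise, every path component of $E\cap\La$ contains a root. So it is of type (i), and it contains exactly one root. Thus $E$ lies within $4L$ of $E\cap Z$. Moreover, an arc in $E$ with both ends in $Z$ cannot enter $\La\setminus R$, since it would have to leave through the root where it entered. So $E\cap Z$ is path connected. Then $q(E\cap Z)$ is a flat set of $h$, and (a) holds. \qed

\begin{prop}\label{slab}
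For all integers $L,k\geq1$ there is $D$ with the following property. For every integer $m$ there is a phase on $B_{m+k}\setminus B_m$, of slope $\leq 1/L$, each of whose flat sets lies within distance $D$ of a relator. If $\Ga$ has property A, the phase can be chosen so that its flat sets have diameter $\leq D$.
\end{prop}

\pf We may assume that $m+k\geq0$. Choose $N\geq1$ with $\kappa^N\leq1/L$. We start at the layer $n_0=\max(m+1-N,0)$.

If $n_0=0$, take $h=0$ on $U_0=\Th_0$. It has slope $0$, and its flat sets lie in the fixed finite graph $\Th_0$. If $n_0>0$, let $h$ be $0$ at the vertices of $U_{n_0}$ and wind once around $\T$, at unit speed, along each edge. It has slope $1$. Its flat sets contain no closed edge, so they have diameter $\leq2$.

Now apply \ref{step} repeatedly, until $h$ is defined on $B_{m+k}\setminus B_{n_0-1}$. This takes at most $N+k$ steps. In both cases the slope on $U_n$ is $\leq1/L$ for all $n\geq m+1$. By induction on the number of steps, each flat set lies within distance $(N+k)(d_0+4L)$ either of a set of diameter $\leq\max(4L,\mathrm{diam}\,\Th_0)$, or of a relator. If $\Ga$ has property A, only the first alternative is needed. These bounds do not depend on $m$, and every point lies in a relator. It remains to restrict $h$ to $B_{m+k}\setminus B_m$. \qed


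\section{Coarse Geometry of Graphical Small Cancellation Groups}

\subsection{Exactness and Asymptotic Dimension}

Give $G$ its word metric, and put $G_{m,k}=\{x\in G: m<\ell(x)\leq m+k\}$.

\begin{num}\label{twocol}
{\bf Lemma}: \emph{For all integers $r,k\geq1$ there is $D$ such that every $G_{m,k}$ has a colouring by two colours in which each $r$-component of either colour lies within distance $D$ of a relator. If $\Ga$ has property A, these components can be required to have diameter $\leq D$.}
\end{num}

\pf By \ref{nott}, a geodesic of length $\leq r$ between points of $G_{m,k}$ lies in $B_{m+k+r}\setminus B_{m-r}$. Apply \ref{slab} to this set, with $L=4r$, and then \ref{colour}. \qed

\begin{st}\label{main}
(exactness): Let $\Ga$ be a $C'(1/6)$ family of finite graphs over a finite alphabet, as in \ref{pres}. The following are equivalent:
\begin{enumerate}
\item $\asdim G(\Ga)\leq2$;
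\item $G(\Ga)$ has finite asymptotic dimension;
\item $G(\Ga)$ is exact;
\item $\Ga$ has property A;
\item for every $\eta>0$, all but finitely many $\Ga_i$ have density $\leq1+\eta$.
\end{enumerate}
\end{st}

\pf We have $1\Rightarrow2\Rightarrow3\Rightarrow4$ by \ref{coarse} and \ref{facts}.1, and $4\Leftrightarrow5$ by \ref{graphs}.

Assume 4. We use the Hurewicz theorem of Bell and Dranishnikov (Theorem 1 in \cite{BD}): if $f:X\rmap Y$ is a Lipschitz map from a geodesic space to a metric space and, for each radius, the family of preimages of the balls of that radius has asymptotic dimension $\leq n$, then $\asdim X\leq\asdim Y+n$. Let $f:\Om\rmap\mathbb{R}$ be equal to $\ell$ on the vertices and linear on the edges. It is $1$-Lipschitz. The preimages of the balls of a given radius lie within distance $1$ of sets $G_{m,k}$ with $k$ fixed. By \ref{twocol}, the family $(G_{m,k})_m$ has asymptotic dimension $\leq1$. So $\asdim G\leq2$. \qed

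\begin{num}
{\bf Remark}: Condition 5 does not involve the labelling. It also shows that the obstruction found by Willett (\cite{Wi}) is the only one, up to bounded subdivision. Indeed, if 5 fails for some $\eta$, then infinitely many $\Ga_i$ contain a subgraph $H$ which is minimal with $|E(H)|>(1+\eta)|V(H)|$. Such an $H$ is connected and is not a cycle. It has no vertex of degree $\leq1$, and no path of more than $1+1/\eta$ edges whose interior vertices have degree two. So it is a bounded subdivision of a graph of minimal degree at least three.
\end{num}

Engel and Marcinkowski conjectured, in connection with Burghelea's conjecture, that if a group has finite asymptotic dimension, then so does the quotient of the centralizer of an element $z$ by $\langle z\rangle$ (Conjecture B in \cite{EM}). We do not settle this conjecture. However, the groups $G(\Ga)$ cannot be the quotient in a counterexample:

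\begin{num}
{\bf Corollary}: \emph{If $G(\Ga)$ is the quotient of a countable group of finite asymptotic dimension by an amenable normal subgroup, then $\asdim G(\Ga)\leq2$.}
\end{num}

\pf Property A passes to quotients by amenable normal subgroups (average the measures $\xi_x$ over the subgroup; see \cite{No}). So $G(\Ga)$ is exact, and \ref{main} applies. \qed

\subsection{The Case of Coarse Embeddings}

Without any assumption on the geometry of $\Ga$, we have:

\begin{prop}\label{four}
For every integer $r\geq1$ there are a number $D$ and a colouring of $G$ by four colours such that each $r$-component of each colour lies within distance $D$ of a relator.
\end{prop}

\pf The sets $G_{jr,r}$, $j\in\mathbb{Z}$, partition $G$. Two distinct ones whose indices $j$ have the same parity are at distance $>r$. Colour each of them by \ref{twocol}, using one pair of colours for $j$ even and another pair for $j$ odd. \qed

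\begin{st}\label{hilbert}
(coarse embeddings): Let $\Ga$ be as in \ref{main}. Then $G(\Ga)$ embeds coarsely in Hilbert space if and only if $\Ga$ does.
\end{st}

\pf One implication follows from \ref{facts}.1. For the other we use the criterion of Dadarlat and Guentner (section 3 in \cite{DG}). For a Cayley graph it reads as follows: $G$ embeds coarsely in Hilbert space provided that, for every $\theta>0$, there is a partition of unity $(\varphi_j)$ on $G$ such that $\sum_j|\varphi_j(x)-\varphi_j(y)|\leq\theta$ for adjacent $x,y$, and the family of supports embeds coarsely in Hilbert space.

Take the colouring of \ref{four}. For each $r$-component $C$ of a colour put
\[ \psi_C(x)=\max\Big(0,\,1-\frac{2\,d(x,C)}{r}\Big),\qquad \varphi_C=\psi_C\Big/\sum_{C'}\psi_{C'} .\]
At each point at most four of the $\psi_C$ are non-zero, and their sum is at least $1$. Hence, for adjacent $x,y$,
\[ \sum_C|\varphi_C(x)-\varphi_C(y)|\leq 2\sum_C|\psi_C(x)-\psi_C(y)|\leq 32/r .\]
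Each support lies within $D+r$ of a relator. By \ref{facts}.1, the nearest point maps are uniform quasi-isometric embeddings of the supports in the $\Ga_i$. So the family of supports embeds coarsely if $\Ga$ does. Since $r$ is arbitrary, the criterion applies. \qed

\medskip
By \cite{Yu}, the coarse Baum-Connes conjecture holds for $G(\Ga)$ whenever $\Ga$ embeds coarsely in Hilbert space.

\subsection{Examples}

\begin{num}\label{examples}
{\bf Examples}:
\begin{enumerate}
\item Cycles have density $1$. So all finitely generated classical $C'(1/6)$ groups have asymptotic dimension at most two; this case is due to Sledd (\cite{Sl}). The fundamental group of the closed orientable surface of genus two is one of them, so the bound in \ref{main} is sharp.

\item Let $(\Delta_i)$ be any sequence of finite connected cubic graphs. Let $\Ga_i$ be obtained by cutting each edge of $\Delta_i$ into $l_i$ edges, and suppose that $\Ga$ is given a $C'(1/6)$ labelling. (One exists when the $l_i$ grow fast enough: use long words with small overlaps on the edges.) In $\Ga_i$ the ratio of edges to vertices is $3l_i/(3l_i-1)$. In a subgraph without vertices of degree $\leq1$, the number $|E|-|V|$ is half the number of vertices of degree three, so it is at most $|E|/(3l_i)$. Hence the density of $\Ga_i$ is $3l_i/(3l_i-1)$. By \ref{main},
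\[ \asdim G(\Ga)\leq2\ \ \mbox{if } l_i\to\infty,\qquad G(\Ga)\mbox{ is not exact otherwise.} \]

\item In the previous example take $(\Delta_i)$ to be an expander, and $l_i\to\infty$. The group has asymptotic dimension at most two, and it contains rescaled copies of all the $\Delta_i$. A bound $D$ linear in $r$ in \ref{coarse}.1 would survive the rescaling and give the expander finite asymptotic dimension. So the Assouad-Nagata dimension of the group is infinite. Thus the linear control obtained in \cite{Sl} does not extend to exact graphical groups.

\item There are families of regular graphs of degree at least three, with girth tending to infinity, which embed coarsely in Hilbert space (\cite{AGS}). By \ref{main} and \ref{hilbert}, \emph{every} $C'(1/6)$ labelling of such a family gives a group which embeds coarsely and is not exact. Compare with \cite{Os}, where the first such groups were obtained from walls on the graphs and additional conditions on the pieces.
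\end{enumerate}
\end{num}

\end{document}
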